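# On Arthur's ellipticity conjecture for cusp forms over function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Galois parameter in V. Lafforgue's decomposition of the cusp forms of a split semisimple group over a function field comes from an elliptic Arthur parameter. There is no restriction on the level, the characteristic or the local components. In particular, a cusp form is tempered at the unramified places exactly when its parameter is irreducible. The proof takes place on $\mathrm{Bun}_G$ and rests on the hard Lefschetz theorem for the determinant line bundle.

## 1. Main result

Fix a smooth projective geometrically connected curve $X$ over $k=\mathbb F_q$, with function field $F$, and a split semisimple group $G$ over $k$. We identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. Write $\widehat G$ for the dual group and $\mathfrak g$ for its Lie algebra. Let $D$ be an effective divisor and $\mathcal W$ the Weil group of $U=X-D$.

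For $\mathrm{GL}(r)$, L. Lafforgue [LL] attaches to each cuspidal representation a Galois representation that is irreducible and pure. For general $G$, V. Lafforgue [VL] decomposes the cusp forms of level $D$ as $\bigoplus_\sigma\mathfrak H_\sigma$, over semisimple parameters $\sigma:\mathcal W\to\widehat G$. Irreducibility and purity both fail here, already for $\mathrm{Sp}_4$. Arthur's conjectures [Ar] replace them by a single statement.

An *Arthur parameter* is a homomorphism $\psi:\mathcal W\times \mathrm{SL}_2\to\widehat G$ that is algebraic on $\mathrm{SL}_2$, and continuous, semisimple and pure of weight zero on $\mathcal W$. It is *elliptic* if its centralizer is finite. Put
$$\sigma_\psi(\gamma)=\psi\big(\gamma,\operatorname{diag}(q^{\deg\gamma/2},q^{-\deg\gamma/2})\big).$$

**Theorem 1.1.** *If $\mathfrak H_\sigma\neq0$, then $\sigma=\sigma_\psi$ for an elliptic Arthur parameter $\psi$.*

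This is the conjecture of V. Lafforgue [VL, Conj. 12.7] for split semisimple groups.

**Corollary 1.2.** *Let $\pi$ be a cuspidal representation contributing to $\mathfrak H_\sigma$. The following are equivalent:*

1. *$\pi$ is tempered at one place of $U$;*
2. *$\pi$ is tempered at every place of $U$;*
3. *the image of $\sigma$ lies in no proper parabolic subgroup.*

*If they hold, $\pi$ is not CAP.*

**Remark 1.3.** We do not treat non-split groups or the residual spectrum, and we prove no multiplicity formula.

### 1.1. Earlier work

Sawin and Templier [ST] proved temperedness at unramified places, assuming a monomial geometric supercuspidal component and base change. In [ST, §11] they prove (3)⇒(2)⇔(1), and point out that the converse is predicted by Arthur's conjectures. Ciubotaru and Harris [CH] constrained Satake parameters under other local hypotheses. For everywhere unramified forms, Gaitsgory, V. Lafforgue and Raskin [GLR] state the ellipticity conjecture and announce work in progress on it.

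The closest results at arbitrary level are two recent preprints. In [O1], the absolute values of the Satake parameters of a cusp form are shown to be governed by one nilpotent orbit. In [O2], this is used to factor $\sigma$ through $\mathcal W\times\mathrm{SL}_2$, and ellipticity is explicitly not asserted. Our proof uses neither.

Ellipticity cannot be read from the size of Hecke eigenvalues, since unitary Eisenstein series satisfy the same bounds. It is the part of Arthur's prediction that distinguishes the discrete spectrum from the continuous one.

### 1.2. Outline of the proof

Let $f\in\mathfrak H_\sigma$ be nonzero. In §3 we find an irreducible perverse sheaf $P$ on $\mathrm{Bun}_{G(D)}$ whose trace function is not orthogonal to $f$, and whose Hecke transforms are locally constant along the curve. As in [ST], we use all the fields $\mathbb F_{q^n}$ at once, but we do not base change $f$.

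In §4, hard Lefschetz attaches to $P$ a *cell* of irreducible sheaves and a homomorphism $\pi_1(U_{\bar k})\times \mathrm{SL}_2\to\widehat G$. Hecke operators act on the cell through representations of the centralizer $Z$ of this homomorphism.

In §5 the Hecke modification moves over the complete curve. The determinant bundle then gives a secondary invariant, a height. A further Hecke modification changes the height by the Casimir tensor of $Z$. This turns the multiplicity spaces of a cell into Harish-Chandra bimodules.

In §6 we deduce that only finitely many members of a cell meet the support of $f$. In §7 this expresses the point mass at $\sigma$ as a measure with polynomial density on finitely many compact tori of Arthur parameters. One of these tori must then be a point, and that parameter is elliptic.

Several ideas come from earlier work.

* Hecke-lisse sheaves, and projection onto them, come from [AGKRRV]. At level one, a statement stronger than Proposition 3.2 follows from the trace theorem of those authors; see [GLR].
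* The averaging functors are those of [FGV].
* Section 4 is modelled on Lusztig's cells as treated by Bezrukavnikov [Be], and uses a construction of Drinfeld and Lafforgue–Zhu [LZ].
* The action of the determinant bundle, and the appearance of Harish-Chandra bimodules, go back to the derived Satake equivalence [BF]. For related Chern class calculations, see [FYZ, Liu].
* The height imitates Beilinson's height pairing over function fields.

## 2. Preliminaries

We may enlarge $D$, so we assume $D\ne0$. Let $\mathcal B=\mathrm{Bun}_{G(D)}$ be the stack of $G$-bundles trivialized along $D$. Any quasi-compact open subset of $\mathcal B$ becomes a scheme when $D$ is replaced by a large multiple. Fix $o\in U(\bar k)$, and put $\Gamma=\pi_1(U_{\bar k},o)$ and $k_n=\mathbb F_{q^n}$.

Fix a faithful representation $V$ of $\widehat G$, of dimension $r$. Since $\wedge^rV=1$, every irreducible representation occurs in a tensor power of $V$. A parameter $\sigma$ gives a local system $V_\sigma$ on $U$. It also gives a character $u\mapsto u(\sigma)$ of the Hecke algebra $\mathbb T$ away from $D$, by which $\mathbb T$ acts on $\mathfrak H_\sigma$.

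### 2.1. Parameters

Let $\mathfrak g_j(\sigma)$ be the subspace of $\mathfrak g$ on which $\sigma(\gamma)$ acts by $q^{j\deg\gamma}$ for all $\gamma$.

**Lemma 2.1.** *A semisimple $\sigma$ comes from an elliptic Arthur parameter if and only if $\dim\mathfrak g_0(\sigma)=\dim\mathfrak g_1(\sigma)$. In particular, this property depends only on the character of $\mathbb T$.*

*Proof.* If $\sigma=\sigma_\psi$, purity shows that $\mathfrak g_j$ is the weight $2j$ space of the $\mathrm{SL}_2$-module $\mathfrak g^{\psi(\mathcal W)}$. If $\psi$ is elliptic, this module has no invariants, so the dimensions agree.

Conversely, $\bigoplus_{j\in\mathbb Z}\mathfrak g_j$ is a graded reductive Lie algebra. By Vinberg's theorem, the connected group with Lie algebra $\mathfrak g_0$ has an open orbit on $\mathfrak g_1$. If the dimensions agree, a point $e$ of this orbit has zero centralizer in $\mathfrak g_0$. Complete $e$ to a graded $\mathfrak{sl}_2$-triple with neutral element $h$. Then $\gamma\mapsto\sigma(\gamma)q^{-h\deg\gamma/2}$ is semisimple and commutes with the triple, and the resulting $\psi$ has finite centralizer.

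The Zariski closure of $\psi(\mathcal W)$ is reductive with finite center, so all its characters have finite order. Hence $\psi|_{\mathcal W}$ is pure of weight zero by [LL]. The last assertion is Chebotarev's theorem for the adjoint representation. ∎

An automorphic representation $\pi$ of level $D$ over $k_n(X)$ is a subquotient of a representation induced from a cuspidal representation of a Levi subgroup [MW]. So [VL] gives it a parameter $\sigma_\pi$.

**Lemma 2.2.** *The slopes of $V_{\sigma_\pi}$ along $D$ are bounded independently of $n$ and $\pi$.*

*Proof.* Let $v$ be a place of multiplicity $m$ in $D$, with local field $\kappa((t))$. The semisimplified restriction of $\sigma_\pi$ at $v$ is the local parameter of $\pi_v$ [GL]. This agrees with the parameter of [FS] by [LH], and so is compatible with automorphisms of the local field.

For $j\ge m$, let $\tau_j$ be the automorphism $t\mapsto t+t^{j+1}$. By the Cartan decomposition, it fixes every double coset of the $m$th congruence subgroup. Hence it fixes the isomorphism class of $\pi_v$. It therefore fixes the class of the part $\rho$ of largest slope $s$ in the semisimplified local representation on $V$. Assume $s>0$, and put $d=\dim\rho\le r$ and $M=\lfloor s/2\rfloor$.

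By [DH, Thm. 4.6], there is $g\in\kappa((t))^\times$ such that
$$\varepsilon(\rho\otimes\chi,dt)=\chi(g)\,\varepsilon(\rho,dt)$$
for all characters $\chi$ trivial on $1+t^M\kappa[[t]]$. Replacing $dt$ by $a\,dt$ multiplies $g$ by $a^d$. Therefore
$$\tau_j(g)/g\equiv(1+(j+1)t^j)^d \pmod{t^M},\qquad j\ge m.\tag{2.1}$$
We show by induction on $d$ that (2.1) bounds $M$.

Let $p=\operatorname{char}k$. If $p\nmid d$ and $M\geq m+2$, the coefficient of $t^j$ gives $\operatorname{val}(g)\equiv d(j+1)\pmod p$ for both $j=m$ and $j=m+1$. This is impossible.

If $p\mid d$, then $\tau_j$ fixes $dg/g$ modulo $t^M\,dt/t$. If $dg/g$ has leading term $ct^b\,dt/t$, then $\tau_j$ changes it by $c(b+j)t^{b+j}\,dt/t$ plus higher terms. Hence $dg/g=0$ or $b\ge M-m-1$. In either case $g$ is a $p$th power modulo $1+t^{M-m-1}\kappa[[t]]$. Its $p$th root satisfies (2.1) with $d/p$ and $(M-m-1)/p$ in place of $d$ and $M$. ∎

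### 2.2. Pure complexes

Stacks are taken over $\bar k$. Our complexes are bounded and constructible on each quasi-compact open subset, and have a Weil structure over some finite field. They are mixed by [LL]. Put $\langle1\rangle=[1](\frac12)$. Truncations $\tau_{\le i}$ are perverse. *Pure* means pure of weight zero. A *simple sheaf* is a pure, geometrically irreducible perverse sheaf.

We write $\operatorname{Hom}$ for the **weight zero part** of the space of geometric morphisms. It is an inverse limit of finite-dimensional spaces over quasi-compact opens, so factorizations may be checked on each such open. We have
$$\operatorname{Hom}(K,K')=0\quad\text{if $K$ has weights $<0$ and $K'$ has weights $\ge0$.}\tag{2.2}$$

We use the decomposition and relative hard Lefschetz theorems [BBD, Sun]. A pure complex is a locally finite sum of shifts $P\langle i\rangle$ of simple sheaves, and we call these $P$ its *summands*. A morphism of pure complexes that vanishes on perverse cohomology carries $\tau_{\le i}$ into $\tau_{\le i-1}$. A morphism between a simple sheaf and a pure complex is split exactly when it is nonzero on perverse cohomology. A sheaf *meets* an open set if its support does.

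For $K$ of weights $\le0$, put $K^{\rm top}=\bigoplus_i\operatorname{gr}^W_i({}^pH^iK)[-i]$.

**Lemma 2.3.** *There is a morphism $K\to K^{\rm top}$ through which every morphism from $K$ to a complex of weights $\geq0$ factors. If $K$ is extended by zero from a quasi-compact open, then $K^{\rm top}$ has finitely many summands.*

*Proof.* By (2.2), the projection of $\tau_{\le i}K$ to the $i$th term of $K^{\rm top}$ extends to $K$. Suppose a morphism out of $K$ vanishes on $\tau_{<i}K$. By (2.2), its restriction to $\tau_{\le i}K$ factors through the $i$th term. Subtract the resulting morphism and induct on $i$. Each summand of $K^{\rm top}$ receives a nonzero morphism from $K$, so it meets the open in question. ∎

### 2.3. Hecke functors

Geometric Satake gives functors $H_{W_1\boxtimes\dots\boxtimes W_m}$ from complexes on $Y\times\mathcal B$ to complexes on $Y\times \mathcal B\times U^m$, for any parameter stack $Y$. They are compatible with composition, permutation and fusion, and $H_1K=K\boxtimes\mathbb C$. We normalize their Weil structures so that they induce the usual Hecke operators on trace functions over $k_n$, for $n$ odd. Let $T_W$ be the fiber of $H_W$ at $o$.

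On the stack of modifications $\mathcal E\dashrightarrow\mathcal E'$, these functors pull back from $\mathcal E'$, tensor with a Satake sheaf $\mathcal S$, and push forward along a projective map to $\mathcal E$. They therefore preserve purity.

Let $\mathcal L$ be the inverse determinant of cohomology for a faithful representation of $G$. The line bundle $\mathcal L(\mathcal E')\otimes\mathcal L(\mathcal E)^{-1}$ is relatively ample. Its Chern class
$$L_W:T_W\to T_W\langle2\rangle$$
satisfies hard Lefschetz on ${}^pH^*(T_WP)$ for every simple sheaf $P$.

Consider now $\mathcal S_{V\boxtimes W}$, with the first point $x$ moving and the second fixed at $o$. The two orders of convolution give two Chern classes for the modification at $x$. Call them $L^{\rm out}$, for the order $H_VT_W$, and $L^{\rm in}$, for the order $T_WH_V$.

The two line bundles are canonically isomorphic for $x\neq o$. So $L^{\rm in}-L^{\rm out}$ lifts canonically to a class with supports in the fiber $x=o$. Since $\mathcal S_{V\boxtimes W}$ is locally acyclic over the curve, this class is an element $\Omega\in\operatorname{End}_{\widehat G}(V\otimes W)$. We write
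$$L^{\rm in}-L^{\rm out}=[o]\,\Omega.\tag{2.3}$$

The same holds for any representation in place of $V$. Restricting (2.3) to $x=o$, we see that the operator attached to one factor of $T_{W\otimes W'}$ does not depend on the order of the factors. Moreover $L_{W\otimes W'}=L_W+L_{W'}$.

**Lemma 2.4.** *The operator $\Omega$ is the action of a nondegenerate invariant symmetric tensor in $\mathfrak g\otimes\mathfrak g$, independent of $V$ and $W$.*

*Proof.* We may assume $V$ and $W$ irreducible. Let $T\subset G$ be a maximal torus. Let $(\mu,\nu)$ be the trace form, on cocharacters, of the representation defining $\mathcal L$. It is positive definite and Weyl invariant.

Take $\mathcal E$ trivial, and use $T$-equivariant cohomology over the fraction field of $H_T^*(\mathrm{pt})$. This is a fiber functor on the Satake category. Localization at the fixed points gives its weight decomposition $\bigoplus V_\mu$ for a maximal torus. The cohomology of $\mathcal S_{V\boxtimes W}$ over the complete curve is $H^*(X)\otimes V\otimes W$.

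In either convolution space, the fixed locus is a disjoint union of copies of $X$ indexed by pairs $\mu,\nu$. By Riemann–Roch, the two classes restrict on such a copy to
$$\lambda_\mu+a_\mu[o]\qquad\text{and}\qquad \lambda_\mu+\big(a_\mu\pm(\mu,\nu)\big)[o].$$
Here the sign is universal, and the classes $\lambda_\mu=\pm(\mu,\cdot)\in H^2_T(\mathrm{pt})$ are distinct. Since $[o]^2=0$, comparing generalized eigenspaces in (2.3) shows that the diagonal block of $\Omega$ on $V_\mu\otimes W_\nu$ is $\pm(\mu,\nu)$.

The Casimir tensor of this form has the same diagonal blocks. These blocks determine an invariant element of $\operatorname{End}V\otimes\operatorname{End}W$, because $\operatorname{End}V$ is generated by its zero weight space. ∎

## 3. Hecke-lisse sheaves

In this section we pass from a cusp form to a simple sheaf. We first give a criterion for being Hecke-lisse that can be checked on trace functions. We then construct a virtual complex satisfying it.

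### 3.1. A criterion

Fix a finite Frobenius-stable set $\Lambda$ of irreducible local systems on $U_{\bar k}$. A simple sheaf on $Y\times\mathcal B\times U^m$ is *split in the $i$th variable* if it is an external product with a member of $\Lambda$ in that variable. It is *split* if it is split in every variable. A simple sheaf $P$ on $Y\times \mathcal B$ is *Hecke-lisse* if all summands of $H_VP$ are split.

In that case the summands of $H_{V^{\boxtimes m}}P$ are split in the variable applied first. By symmetry they are split in every variable. It follows that all summands of all $T_WP$ are Hecke-lisse.

For any simple $P$, write
$$\bigoplus_i{}^pH^i(H_{V^{\boxtimes r}}P)[-i]=K^{\rm s}(P)\oplus K^{\rm ns}(P)$$
for the split and non-split parts. This complex is $S_r$-equivariantly isomorphic to $H_{V^{\boxtimes r}}P$. Let $\operatorname{Alt}$ denote the sign part of the restriction to the diagonal. Since $\wedge^rV=1$,
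$$\operatorname{Alt}K^{\rm s}(P)\oplus\operatorname{Alt}K^{\rm ns}(P)\cong P\boxtimes\mathbb C_U.\tag{3.1}$$

**Lemma 3.1.** *If $P$ is not Hecke-lisse, then $\operatorname{Alt}K^{\rm s}(P)=0$.*

*Proof.* Add a variable numbered $0$. Let $K_0$ be the part of $H_{V^{\boxtimes(r+1)}}P$ that is split in the variables $1,\dots,r$ but not in the variable $0$. Its $r+1$ conjugates under $S_{r+1}$ have no summand in common. So on the diagonal, the $S_r$-sign part of $K_0$ is a direct factor of $H_{\wedge^{r+1}V}P=0$.

Suppose $\operatorname{Alt}K^{\rm s}(P)\ne0$. By (3.1), the $P$-isotypic part $P\boxtimes\mathcal M$ of $K^{\rm s}(P)$ has $\operatorname{Alt}\mathcal M\neq0$. Let $K'$ be the non-split part of $H_VP$. Then $K'\boxtimes\mathcal M$ is an equivariant direct factor of $K_0$. Hence $K'\otimes\operatorname{Alt}\mathcal M=0$, and so $K'=0$. ∎

### 3.2. Detecting a cusp form

Choose a Weil structure over $k$ on each Frobenius-stable simple sheaf. A virtual complex $K$ over $k$ has a class $[K]=\sum c_P[P]$. The sum runs over these sheaves, and $c_P$ is the trace of Frobenius on the virtual multiplicity space. Hecke functors and pullbacks act linearly on these classes.

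Let $\operatorname{tr}_n$ denote the trace function over $k_n$. Then $\operatorname{tr}_1K=\sum c_P\operatorname{tr}_1P$. A cusp form $f$ has finite support, so the Petersson product $\langle g,f\rangle$ is defined for every function $g$.

**Proposition 3.2.** *Let $0\neq f\in\mathfrak H_\sigma$, and let $\Lambda$ be the set of geometric constituents of $V_\sigma$. There is a Frobenius-stable Hecke-lisse simple sheaf $P$ on $\mathcal B$ with $\langle\operatorname{tr}_1P,f\rangle\neq0$.*

*Proof.* Write $V_\sigma=E_1\oplus\dots\oplus E_s$, with the $E_i$ irreducible and of non-increasing weights. Throughout, $n\equiv1$ modulo a sufficiently divisible even integer. Then each $E_i$ stays irreducible over $k_n$.

*Step 1: a Hecke operator.* For a semisimple local system $\mathcal V$ of rank $r$ on $U_{k_n}$, form the following product of $L$-functions over $k_n$:
$$\Psi_n(\mathcal V)=\prod_iL(z_i,\mathcal V\otimes E_i^*)\prod_{j<i}L\Big(\frac{z_i}{q^nz_j},E_j\otimes E_i^*\Big)^{-1}.$$
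Expand it as a power series in $z_1,z_2/z_1,\dots,z_s/z_{s-1}$. Let $\Phi_{d,n}(\mathcal V)$ be the coefficient of $z_1^{d_1}\cdots z_s^{d_s}$.

Suppose the slopes of $\mathcal V$ obey the bound of Lemma 2.2. By the Grothendieck–Ogg–Shafarevich formula, there is $C$ independent of $n$ that bounds the degree of the numerator of $L(z,\mathcal V'\otimes E_i^*)$ for all $\mathcal V'\subset\mathcal V$. We claim that if all $d_i>C$, then
$$\Phi_{d,n}(\mathcal V)\neq0\ \Longrightarrow\ \mathcal V\text{ is geometrically isomorphic to }V_\sigma.\tag{3.2}$$

The coefficient is polynomial in the unramified twists of the constituents of $\mathcal V$. We may therefore assume these twists generic, so that all the poles below are simple. The coefficient of $z_2^{d_2}\cdots z_s^{d_s}$ is $L(z_1,\mathcal V\otimes E_1^*)$ times a polynomial in $z_1^{-1}$. Since $d_1>C$, its coefficient of $z_1^{d_1}$ is a sum of residues at the poles $c\in\mathbb C^\times$.

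At such a pole, $\mathcal V=\mathcal V'\oplus\big(E_1\otimes(q^nc)^{-\deg}\big)$. The residue is a constant times the analogous coefficient for $\mathcal V'$ and $E_2,\dots,E_s$. Induction gives (3.2).

Now take $n=1$ and $\mathcal V=V_\sigma$. The local system $(E_i\oplus\dots\oplus E_s)\otimes E_i^*$ has weights $\le0$ and contains the trivial one. Its $L$-function therefore has a pole at $1/q$. Multiply it by a polynomial $P_i$ so that this pole becomes simple and no other remains. The same residue calculation shows that the coefficient of $z^d$ in $\Psi_1(V_\sigma)\prod P_i(z_i)$ is nonzero when all $d_i$ are large. So we can fix $d$, with all $d_i>C$, such that $\Phi_{d,1}(V_\sigma)\ne0$.

*Step 2: a virtual complex.* The coefficient of $z^j$ in $L(z,V_{\sigma_\pi}\otimes E^*)$ is the eigenvalue on $\pi$ of the Hecke operator induced by the functor
$$K\mapsto R\Gamma_c\big(U^j,H_{V^{\boxtimes j}}K\otimes E^{*\boxtimes j}\big)^{S_j}.$$
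The other factors of $\Psi_n$ contribute traces of $\mathrm{Frob}^n$ on fixed virtual vector spaces. So there is a virtual functor $\Phi$ inducing, for every $n$, the Hecke operator with eigenvalues $\Phi_{d,n}(V_{\sigma_\pi})$.

Choose a point at which $f\neq0$. Apply $\Phi$ to the constant sheaf of its residual gerbe, extended by zero. We get a virtual complex $K$ with $\langle\operatorname{tr}_1K,f\rangle\neq0$. Write $[K]=\sum c_P[P]$. It suffices to show that $c_P=0$ unless $P$ is Hecke-lisse.

*Step 3: its constituents.* For $w\in S_r$, let $U^r_w$ be the form of $U^r$ with Frobenius twisted by $w$. Regard $H_{V^{\boxtimes r}}K$ as a virtual complex on $\mathcal B\times U^r_w$. Let $\mathcal T_n$ be the span of the trace functions on $U^r_w(k_n)$ of the Frobenius-stable external products of members of $\Lambda$.

By (3.2) and the spectral decomposition of $L^2(\mathcal B(k_n))$ [MW], the function $\operatorname{tr}_n(H_{V^{\boxtimes r}}K)(b,\cdot)$ lies in $\mathcal T_n$ for every $b$. In other words, it is fixed by the orthogonal projection $\Pi_n$ onto $\mathcal T_n$ in the second variable.

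Restrict to a quasi-compact open subset of $\mathcal B$. After pulling back to higher level, which is fully faithful on perverse sheaves, we may assume it is a scheme. Make the modulus for $n$ more divisible. Then
$$\operatorname{tr}_n(H_{V^{\boxtimes r}}K)=\sum_Qc_Q(n)\operatorname{tr}_nQ,$$
a finite sum over Frobenius-stable simple sheaves. The functions $\operatorname{tr}_nQ$ are asymptotically orthonormal as $n\to\infty$ [Ka, §1.7].

If $Q$ is split, then $\Pi_n$ fixes $\operatorname{tr}_nQ$. If $Q$ is not split, and $\mathcal A$ is an external product of members of $\Lambda$, then $R\Gamma_c(U^r,Q\otimes\mathcal A^*)$ has no perverse cohomology in the top degree $r$. Deligne's bounds then give $\|\Pi_n\operatorname{tr}_nQ\|\to0$.

It follows that $c_Q(n)=0$ for non-split $Q$ and all large $n$ in the progression. A linear combination of exponentials with this property vanishes on the whole progression, so $c_Q(1)=0$.

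Thus $\sum c_P[K^{\rm ns}(P)]=0$ on $\mathcal B\times U^r_w$, for every $w$. Restrict to the diagonal, multiply by $\operatorname{sgn}(w)/r!$, and sum over $w$. By (3.1) and Lemma 3.1, we obtain
$$\sum_{P\text{ not Hecke-lisse}}c_P[P\boxtimes\mathbb C]=0.$$
Hence all these $c_P$ vanish. ∎

## 4. Cells

We attach a nilpotent orbit to every simple sheaf, and show that the Hecke action becomes exact once the orbit is fixed. Sections 4.1 and 4.2 use only the functors $T_W$ and the classes $L_W$. They apply to $Y\times\mathcal B$, and also to the stack over $X-o$ that appears in §5.

### 4.1. The nilpotent orbit

The classes $L_W$ are natural in $W$, so their matrix coefficients define a map $T_{\mathcal O(\widehat G)}\to\mathrm{Id}\langle2\rangle$, where $\widehat G$ acts on itself by conjugation. By additivity this map is a derivation at the identity, so it factors through $T_{\mathfrak g^*}$. By §2.3 it commutes with all $T_W$.

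Grade $\mathcal O(\mathfrak g)$ with $\mathfrak g^*$ in degree $2$. For every finite-dimensional graded subrepresentation $I\subset\mathcal O(\mathfrak g)$, we obtain adjoint maps
$$\varepsilon_I:T_I\to\mathrm{Id},\qquad\eta_I:\mathrm{Id}\to T_{I^*}.$$
The shifts are included in $T_I$ and $T_{I^*}$.

A *module* is a linear functor $S$ from pure complexes to graded vector spaces, compatible with shifts. Maps of modules may have any degree. A simple sheaf $P$ gives a simple module $S_P$, where $S_P(K)$ is the multiplicity space of $P$ in ${}^pH^*K$.

Call $S$ *bounded* if it depends only on the restriction to a quasi-compact open, and its values on simple sheaves are finite-dimensional and lie in a fixed range of degrees. A bounded module has a finite filtration $S^{\ge i}$ by these degrees, with
$$\operatorname{gr}^iS=\bigoplus_PS(P)^i\otimes S_P.$$

Put $\widetilde S(K)=S(T_{\mathcal O(\widehat G)}K)$, now with the regular representation. Then $\widetilde S(T_WK)=W\otimes\widetilde S(K)$, and the maps $\varepsilon_I$ make $\widetilde S(K)$ an equivariant $\mathcal O(\mathfrak g)$-module. For a graded equivariant coherent sheaf $\mathcal F$ on $\mathfrak g$, put
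$$\mathcal F\otimes S=(\mathcal F\otimes_{\mathcal O(\mathfrak g)}\widetilde S)^{\widehat G}.$$
For the trivial bundle $W$ this is $S\circ T_W$, and $L_W$ is induced by the tautological endomorphism of $W$.

**Lemma 4.1.** *For each simple sheaf $P$ there is a nilpotent orbit $\mathbb O_P$ such that the following are equivalent:*

1. *$I$ does not vanish on $\mathbb O_P$;*
2. *$I$ does not annihilate $\widetilde S_P$;*
3. *$\varepsilon_I$ is split at $P$;*
4. *$\eta_I$ is split at $P$.*

*If $P'$ is a summand of $T_WP$, then $\mathbb O_P\subset\overline{\mathbb O}_{P'}$.*

*Proof.* Condition (2) says that $S_P(\varepsilon_I)\neq0$. By adjunction this is equivalent to $S_P(\eta_I)\ne0$. Both can be tested at $P$, so (2), (3) and (4) are equivalent.

If (3) holds for $I$ and $I'$, it holds for $II'$. As $\widehat G\times\mathbb G_m$ is connected, the annihilator of $\widetilde S_P$ is therefore prime. It contains the invariants of positive degree, since a map $P\langle-d\rangle\to P$ with $d>0$ is not split. So it is the ideal of a nilpotent orbit closure. Finally, (3) passes from $P$ to $T_WP$, and then to its summands. ∎

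### 4.2. Exactness

Fix a nilpotent orbit $\mathbb O$. A module $S$ is *over $\overline{\mathbb O}$* if the ideal of $\overline{\mathbb O}$ annihilates $\widetilde S$.

**Lemma 4.2.** *Suppose $\mathbb O\subset\overline{\mathbb O}_P$. For $\mathcal F$ and $S$ over $\overline{\mathbb O}$, the space $(\mathcal F\otimes S)(P)$ is exact in $\mathcal F$ and in $S$, and depends only on $\mathcal F|_{\mathbb O}$.*

*Proof.* Let $I$ generate the ideal of $\overline{\mathbb O}-\mathbb O$. By Lemma 4.1, multiplication $I\otimes\widetilde S(P)\to\widetilde S(P)$ has an $\mathcal O(\mathfrak g)$-linear section. So the module $N=\operatorname{Tor}_i^{\mathcal O(\overline{\mathbb O})}(\mathcal F,\widetilde S(P))$ satisfies $IN=N$.

If $i>0$, a power of $I$ annihilates $N$, because $\mathcal F$ is locally free on $\mathbb O$. The same holds for $i=0$ if $\mathcal F|_{\mathbb O}=0$. In both cases $N=0$. ∎

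On $\mathbb O$, the trivial bundle $W$ has the Jacobson–Morozov filtration $W^{\ge j}$. It is the monodromy filtration of the tautological endomorphism. We call a decreasing and an increasing filtration *opposite* if the space is the direct sum of the intersections $\mathrm{Fil}^{\ge j}\cap\mathrm{Fil}_{\le j}$.

**Lemma 4.3.** *Let $S$ be bounded and over $\overline{\mathbb O}$, and suppose $\mathbb O\subset\overline{\mathbb O}_P$. On $S(T_WP)$, the monodromy filtration of $L_W$ is $(W^{\ge j}\otimes S)(P)$. It is opposite to the filtration $S(\tau_{\le j}T_WP)$.*

*Proof.* Exact functors preserve monodromy filtrations, which gives the first claim. For $S=S_{P'}$, hard Lefschetz identifies this filtration with the filtration by degree.

In general, Lemma 4.2 shows that the two filtrations $W^{\geq j}\otimes S$ and $W\otimes S^{\ge i}$ have bigraded pieces $(\operatorname{gr}^jW\otimes\operatorname{gr}^iS)(P)$. By the previous case, this piece lies in degree $i+j$. In degree $d$, the second filtration is $S(\tau_{\le d-i}T_WP)$. This proves the second claim. ∎

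**Lemma 4.4.** *Suppose $\mathbb O_P=\mathbb O_{P'}$, and $P$ is a summand of some $T_WP'$. Then $S_{P'}$ is a quotient of some $S_P\circ T_{W'}$, and $P'$ is a summand of $T_{W'^*}P$.*

*Proof.* Choose $j$ with $S_P(T_WP')^j\neq0$. Extend $\operatorname{gr}^jW$ to a coherent sheaf $\mathcal F$ on $\overline{\mathbb O}_P$, and put $S=\mathcal F\otimes S_P$. This is a quotient of some $S_P\circ T_{W_1}$.

On simple sheaves with orbit $\mathbb O_P$, the module $S$ is concentrated in degree $j$. So for $i\neq j$, only smaller orbits contribute to $\operatorname{gr}^iS$. Let $I$ generate the ideal of the boundary of $\mathbb O_P$. For large $n$, the map $S\circ T_{I^{\otimes n}}\to S$ lands in $S^{\geq j}$, and it is onto at $P'$. Projecting to $\operatorname{gr}^jS$ and then to $S_{P'}$ gives the first claim. The second follows by adjunction. ∎

Thus "$P'$ is a summand of some $T_WP$ and has the same orbit" is an equivalence relation. Its classes are the *cells*.

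For $P,P'$ in one cell, put $\mathsf m_{P'P}(W)=S_{P'}(T_WP)$. The degree splits the monodromy filtration, so this space is canonically $(\operatorname{gr}W\otimes S_{P'})(P)$. The bundle $\operatorname{gr}W$ carries an action of $\mathfrak{sl}_2$, and $\operatorname{gr}$ commutes with tensor products. Hence $\mathrm{SL}_2^m$ acts on $\mathsf m_{P'P}(W_1\otimes\dots\otimes W_m)$, with raising operators $L_{W_i}$.

Lemma 4.3, applied to $S_{P''}\circ T_W$, gives an isomorphism
$$\mathsf m_{P''P}(W\otimes W')=\bigoplus_{P'}\mathsf m_{P''P'}(W)\otimes\mathsf m_{P'P}(W'),\tag{4.1}$$
where $P'$ runs over the cell. It is compatible with the actions of $\mathrm{SL}_2$. It is also associative, because the multigrading splits all the perverse filtrations involved.

### 4.3. The parameter of a cell

Suppose the cell is Hecke-lisse. Then $\mathsf m_{P'P}(W_1\otimes\dots\otimes W_m)$ is the stalk of a local system on $U^m$ that is a sum of external products. So $\Gamma^m$ acts on it. This action commutes with the $L_{W_i}$ and preserves degrees, hence commutes with $\mathrm{SL}_2^m$. It is compatible with (4.1).

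**Proposition 4.5.** *A Hecke-lisse cell determines a homomorphism $\theta:\Gamma\times\mathrm{SL}_2\to\widehat G$, up to conjugacy, whose image has reductive Zariski closure. Let $Z$ be its centralizer. There are algebraic representations $M_{P'P}$ of $Z$ such that*
$$\mathsf m_{P'P}(W)=(W\otimes M_{P'P})^Z,$$
*with $\Gamma\times\mathrm{SL}_2$ acting on each tensor factor of $W$ through $\theta$. The isomorphism (4.1) is natural for $Z$-equivariant maps.*

*Proof.* We follow [LZ]. Put $\widetilde{\mathsf m}=\widetilde S_{P'}(P)$. An element of $\Gamma\times\mathrm{SL}_2$ acts on the first factor of $\mathsf m_{P'P}(W\otimes\mathcal O(\widehat G))=W\otimes\widetilde{\mathsf m}$. This action is a matrix of endomorphisms of $\widetilde{\mathsf m}$. Actions on different factors commute, so all these matrix entries commute. By fusion, they make $\widetilde{\mathsf m}$ an equivariant sheaf on the scheme of homomorphisms $\Gamma\times\mathrm{SL}_2\to\widehat G$.

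This sheaf lives on the closed subscheme where the action on $V$ factors through the semisimple algebra
$$\prod_{E\in\Lambda,\ j<r}\operatorname{End}(E_o\otimes\operatorname{Sym}^j).$$
That subscheme is of finite type. It is a finite disjoint union of orbits, since reductive groups have vanishing $H^1$.

An invariant function acts on $\mathsf m_{P'P}(W)$ by creating auxiliary tensor factors, acting on them, and contracting them. Applying (4.1) in both orders, it acts by the same scalar as on $\mathsf m_{PP}(1)=\mathbb C$, and also as on $\mathsf m_{P'P'}(1)$. So only one orbit $\widehat G/Z$ occurs, and it is the same throughout the cell.

Take $M_{P'P}$ to be the fiber of $\widetilde{\mathsf m}$ at a base point $\theta$. Every $Z$-map between representations of $\widehat G$ is the value at $\theta$ of an equivariant polynomial in the matrices $\theta(\gamma)$. This gives the last claim. ∎

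We use this formula to extend $\mathsf m_{P'P}$ and (4.1) to all representations of $Z$.

## 5. Heights

Fix a Hecke-lisse cell on $\mathcal B$, and put $\mathfrak z=\operatorname{Lie}Z$. We define an endomorphism of $\mathsf m_{P'P}(V)$ in §5.1, and compute its behavior under Hecke functors in §5.2. In §5.3 we deduce a bimodule structure on $M_{P'P}$.

### 5.1. Definition

Let $N$ be a finite-dimensional graded space with commuting operators $L,\epsilon$ of degree $2$, where $\epsilon^2=0$. Assume that $L$ satisfies hard Lefschetz on $A=N/\ker\epsilon$, centered at $-1$, and on $\ker\epsilon/\operatorname{im}\epsilon$, centered at $0$.

Let $a\in A$ be a lowest weight vector of weight $-j$. It has a lift $\tilde a\in N$ with $L^{j+1}\tilde a\in\operatorname{im}\epsilon$, and this lift is unique modulo $\operatorname{im}\epsilon$. Define a lowest weight vector $\operatorname{ht}(a)$ by
$$L^{j+1}\tilde a\equiv(j+1)\,\epsilon L^j\operatorname{ht}(a)\pmod{\epsilon L^{j+1}A}.$$
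Extend $\operatorname{ht}$ to an $\mathfrak{sl}_2$-endomorphism of $A$.

**Lemma 5.1.** *Let $\omega\in\operatorname{End}A$ have degree zero. Replacing $L$ by $L+\epsilon\omega$ adds to $\operatorname{ht}$ the $\mathfrak{sl}_2$-invariant part of $\omega$.*

*Proof.* The vector $L^{j+1}\tilde a$ changes by $\epsilon\sum_{i=0}^jL^i\omega L^{j-i}a$. If $\omega$ is invariant, this is $(j+1)\epsilon L^j\omega a$. The non-invariant part of $\omega$ has the form $[L,\beta]$. For it the sum is $\epsilon L^{j+1}\beta a$, which does not contribute. ∎

Let $\mathcal H$ be the stack of modifications $\mathcal E\dashrightarrow\mathcal E'$ bounded by $V$, at a point $x$ of the complete curve, with a level structure on $\mathcal E$ only. The map $\pi:\mathcal H\to\mathcal B\times X$ is projective. Over $U$, the bundle $\mathcal E'$ inherits the level structure.

Fix $E\in\Lambda$. Let $P^\sharp$ be the intermediate extension to $\mathcal H$ of $P(\mathcal E')\otimes\mathcal S_V\otimes E^*\langle1\rangle$. Put
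$$N_{P'P}=S_{P'}\big(R\Gamma(X,\pi_*P^\sharp)\big).$$
Let $L$ be the Chern class of the determinant bundle, and $\epsilon$ the class of a point of $X$.

Every summand of $\pi_*P^\sharp$ is an external product with a simple sheaf on $X$, possibly a skyscraper on $D$. The subquotients $N/\ker\epsilon$, $\ker\epsilon/\operatorname{im}\epsilon$ and $\operatorname{im}\epsilon$ come from the groups $H^{-1}$, $H^0$ and $H^1$ of these sheaves. Relative hard Lefschetz for $\pi$ gives the hypotheses above, with
$$A=\operatorname{Hom}_\Gamma(E_o,\mathsf m_{P'P}(V)).$$
Letting $E$ vary, we obtain an endomorphism $\operatorname{ht}$ of $\mathsf m_{P'P}(V)$ that commutes with $\Gamma\times\mathrm{SL}_2$.

### 5.2. Change of height

Decompose $\mathsf m_{P'P}(V\otimes W)$ by (4.1) in its two orders. Applying $\operatorname{ht}$ to the factor for $V$ gives two operators, $\operatorname{ht}^{\rm out}$ and $\operatorname{ht}^{\rm in}$.

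The tensor $\Omega$ is invariant under $\Gamma\times\mathrm{SL}_2$. Projecting its first factor to the invariants therefore gives a nondegenerate tensor $\Omega_{\mathfrak z}=\sum x_i\otimes x^i\in\mathfrak z\otimes\mathfrak z$.

**Proposition 5.2.** *On $\mathsf m_{P'P}(V\otimes W)$ we have $\operatorname{ht}^{\rm in}-\operatorname{ht}^{\rm out}=\Omega_{\mathfrak z}$, acting on $V\otimes W$.*

*Proof.* Repeat the construction of $P^\sharp$ with $\mathcal S_{V\boxtimes W}$, the second point being $o$. Let $K$ be the direct image on $\mathcal B\times X$, and put $N=S_{P'}(R\Gamma(X,K))$.

The class in (2.3) is supported at $o$, so that identity holds on $N$. It reads $L^{\rm in}-L^{\rm out}=\epsilon\omega$. Here $\omega$ acts on $N/\ker\epsilon=\operatorname{Hom}_\Gamma(E_o,\mathsf m_{P'P}(V\otimes W))$, and is the average of $\Omega$ under $\Gamma$ in the first factor.

The two orders of convolution give two filtrations of $N$.

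* We have $K=T_W\pi_*P^\sharp$. The degree filtration of $S_{P'}\circ T_W$ gives a decreasing filtration preserved by $L^{\rm in}$. Its associated graded is $\bigoplus\mathsf m_{P'P''}(W)\otimes N_{P''P}$. The height of this graded space is $\operatorname{ht}^{\rm in}$.
* We have $K=\pi_*K'$, where $K'$ is the sum of $(T_WP)^\sharp$ and a pure complex supported over $D$. The truncations $\tau_{\le j}K'$ give an increasing filtration preserved by $L^{\rm out}$. Its associated graded is the sum of $\bigoplus N_{P'P''}\otimes\mathsf m_{P''P}(W)$ and a space on which $\epsilon=0$. The height of this graded space is $\operatorname{ht}^{\rm out}$.

In these sums $P''$ may be any simple sheaf, but only members of the cell contribute to $N/\ker\epsilon$. In both cases the Lefschetz degree is the total degree minus the filtration index.

We claim that the two filtrations are opposite. Each of them splits compatibly with $\epsilon$. So it suffices to check the claim on the graded pieces of $\operatorname{im}\epsilon\subset\ker\epsilon\subset N$, and hence on the multiplicity spaces $S_{P'\boxtimes\mathcal M}(K)$, for $\mathcal M$ a simple sheaf on $X$. No $\mathcal M$ that occurs is supported at $o$, so we may restrict to $X-o$.

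Over $X-o$, the functors $T_W$ act on complexes on $\mathcal H$, they commute with $\pi_*$, and $K'=T_WP^\sharp$. The multiplicity space is $S(T_WP^\sharp)$, where $S=S_{P'\boxtimes\mathcal M}\circ\pi_*$. This module is bounded and over $\overline{\mathbb O}_P$. The first filtration is the monodromy filtration of $L_W$, by hard Lefschetz. The second is $S(\tau_{\le j}T_WP^\sharp)$.

If $\eta_I$ is split at $P$, then it is split at $P^\sharp$ over $U-o$. It is then nonzero on perverse cohomology at each summand of $P^\sharp$, and so is split there. Thus the orbit closure of each summand contains $\mathbb O_P$. Lemma 4.3 now proves the claim.

So $N$ is bigraded, and the two associated graded spaces are identified with $N$. The operators induced on them differ by $\epsilon\omega_0$, where $\omega_0$ is the component of $\omega$ preserving the bigrading. By Lemma 5.1, the heights differ by the average of $\Omega$ under $\Gamma\times\mathrm{SL}_2$ in the first factor. This average is $\Omega_{\mathfrak z}$. ∎

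### 5.3. Harish-Chandra bimodules

**Theorem 5.3.** *Each $M_{P'P}$ is a $Z$-equivariant $U(\mathfrak z)$-bimodule, whose adjoint action is the differential of the action of $Z$. There are characters $\chi_P$ of $U(\mathfrak z)^Z$ such that this algebra acts by $\chi_{P'}$ on the left and by $\chi_P$ on the right.*

*Proof.* Write $M=M_{P'P}$. The two height operators on $(V\otimes W\otimes M)^Z$ are natural for $Z$-maps in $W$. They therefore come from $Z$-endomorphisms of $V\otimes M$. On invariants, the action of $\mathfrak z$ on $W$ is minus its action on $V\otimes M$. So Proposition 5.2 becomes
$$\operatorname{ht}^{\rm out}-\Big(\operatorname{ht}^{\rm in}+\sum x_ix^i\otimes1\Big)=\sum x_i\otimes x^i\quad\text{in }\operatorname{End}V\otimes\operatorname{End}M.$$

Project $\operatorname{End}V$ orthogonally onto $\mathfrak g$, and pair with $x\in\mathfrak z$ using the form dual to $\Omega$. The two terms on the left give equivariant maps $\mu^{\rm out},\mu^{\rm in}:\mathfrak z\to\operatorname{End}M$. Their difference $\mu^{\rm out}(x)-\mu^{\rm in}(x)$ is the action $x_M$ of $x$.

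By associativity of (4.1), the height operators for the two outer factors of $V\otimes W\otimes V$ commute. Hence $\mu^{\rm out}$ commutes with $\mu^{\rm in}$. It follows that
$$[\mu^{\rm out}(x),\mu^{\rm out}(y)]=[x_M,\mu^{\rm out}(y)]=\mu^{\rm out}([x,y]).$$
Likewise $-\mu^{\rm in}$ is a Lie homomorphism. This gives the bimodule structure.

The left action of an element of $U(\mathfrak z)^Z$ is a sum of composites of the following form: create factors $(V\otimes V^*)^{\otimes m}$, apply operators $\operatorname{ht}^{\rm out}$ and $Z$-maps to them, and contract. Place these factors to the left of $W$ in (4.1). The composite then acts only on $\mathsf m_{P'P'}(1)=\mathbb C$, so it is a scalar depending only on $P'$. Similarly, the right action is a scalar depending only on $P$. For $P=P'$ the two scalars agree, because $M_{PP}$ has a nonzero $Z$-invariant vector. ∎

**Corollary 5.4.** *Let $\Sigma$ be a subset of the cell. Suppose its members all meet one quasi-compact open, and have only finitely many characters $\chi_{P'}$. Then $\Sigma$ is finite. Moreover, every $M_{P'P}$ is finitely generated as a left $U(\mathfrak z)$-module.*

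*Proof.* Each irreducible representation of $Z$ occurs finitely often in $\bigoplus_{P'\in\Sigma}M_{P'P}$, because $T_WP$ is constructible on the open. By Harish-Chandra's theorem [KV, Ch. VII], an admissible module annihilated by an ideal of finite codimension in the center has finite length. Each $M_{P'P}$ is nonzero, so $\Sigma$ is finite. For the last claim, take $\Sigma=\{P'\}$ and use that the adjoint action is locally finite. ∎

## 6. Finiteness of cells on an open set

**Theorem 6.1.** *Let $\mathcal B^\circ\subset\mathcal B$ be a quasi-compact open subscheme. Only finitely many members of a Hecke-lisse cell meet $\mathcal B^\circ$.*

We do not bound the characters $\chi_P$ directly. Instead we construct a family of simple sheaves on $\mathcal B\times\mathcal B$ from the diagonal. For these, a Hecke functor in the first variable can be traded for one in the second, which leaves the first character unchanged. We then transfer the resulting finiteness to $\mathcal B$.

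Let $\mathbb O$ be the orbit of the cell. Call a simple sheaf $Q$ on $Y\times\mathcal B$ *good* if it is Hecke-lisse and $\mathbb O\subset\overline{\mathbb O}_Q$. A pure complex is *good* if all its summands are.

### 6.1. Factoring through good complexes

Put $\mathcal A=\bigoplus_{E\in\Lambda}E^*\otimes E_o$, and
$$R_0K=R\Gamma_c\big(U^r,H_{V^{\boxtimes r}}K\otimes\mathcal A^{\boxtimes r}\big)\langle2r\rangle.$$
Define $K\to R_0K$ using the inclusion $1=\wedge^rV\subset V^{\otimes r}$, the identity element of $\mathcal A_o$, and the Gysin map at $(o,\dots,o)$.

Let $I$ generate the ideal of the union of the nilpotent orbits whose closures do not contain $\mathbb O$. Put $R=T_{I^*}R_0$. Combining the map above with $\eta_I$ gives $\eta:\mathrm{Id}\to R$.

The pair $(R,\eta)$ commutes with all $T_W$. The functor $R$ preserves weights $\le0$ and the property of being extended by zero from a quasi-compact open. Its right adjoint preserves weights $\ge0$.

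**Lemma 6.2.** *At a good simple sheaf, $\eta$ is split. At any other simple sheaf, it vanishes on perverse cohomology.*

*Proof.* By Lemma 4.1, it suffices to treat $Q\to R_0Q$ and the Hecke-lisse condition. For $E\in\Lambda$, the Gysin map $E_o\to H^2_c(U,E\otimes\mathcal A)(1)$ is an isomorphism. This gives the splitting when $Q$ is Hecke-lisse.

Otherwise, by Lemma 3.1, the map factors through the Gysin maps of the non-split summands $Q'$ of $H_{V^{\boxtimes r}}Q$. The fiber of $Q'$ at $(o,\dots,o)$ lies in perverse degrees $\ge-r$. Since $Q'$ is not split, $R\Gamma_c(U^r,Q'\otimes\mathcal A^{\boxtimes r})\langle2r\rangle$ lies in perverse degrees $<-r$. ∎

In particular, a morphism out of $K$ that factors through a good complex also factors through every iterate $\eta^m:K\to R^mK$. The converse holds in the following form.

**Lemma 6.3.** *Let $K$ have weights $\le0$ and lie in perverse degrees $\le c$. Let $Q$ be simple, and suppose that $\alpha:K\to Q\langle d\rangle$ factors through $\eta^m$ for some $m>c+d$. Then $\alpha$ factors through the good part of $\bigoplus_{j<m}(R^jK)^{\rm top}$.*

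*Proof.* Put $K_j=(R^jK)^{\rm top}$. By Lemma 2.3 and adjunction, $R^{j+1}K\to K_{j+1}$ factors through $RK_j$. Composing with $\eta$ gives maps $K_j\to K_{j+1}$, and $\alpha$ factors as
$$K\to K_0\to\dots\to K_m\to Q\langle d\rangle.$$
Split each $K_j$ with $j<m$ into its good part and the rest. Exactly one term of the composite avoids all the good parts. By Lemma 6.2, it contains $m$ maps that vanish on perverse cohomology. So it factors through $\tau_{\le c-m}K_m$, which has no nonzero map to $Q\langle d\rangle$. ∎

### 6.2. The diagonal

Let $\Delta$ be the direct image with compact supports of $\mathbb C$ under the diagonal of $\mathcal B$. It has weights $\le0$.

It is also bounded above in perverse degree. Indeed, a stratum of $\mathcal B$ that is a gerbe over a scheme $Y$ contributes in perverse degrees $\le\dim Y$. Every $G$-bundle has a Borel reduction whose positive root line bundles have degrees bounded below [ST, §8.2], and hence have bounded $h^1$. For each degree, such Borel bundles are parametrized by a scheme of uniformly bounded dimension. So $\dim Y$ is bounded.

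View complexes on $\mathcal B\times\mathcal B$ as kernels. Hecke functors act in the first variable by composition on the left, and in the second by composition on the right. The second action is the usual one up to the Chevalley involution and the sign of $L$. The two actions agree on $\Delta$.

Let $\mathsf D(K)$ be the graded space of morphisms $\Delta\to K\langle d\rangle$ that factor through every $\eta^m$. This definition is symmetric in the two variables. By adjunction,
$$\mathsf D\circ T^{(1)}_W\cong\mathsf D\circ T_W^{(2)}.\tag{6.1}$$
Call a simple sheaf $Q$ on $\mathcal B\times\mathcal B$ a *generator* if $S_Q$ is a quotient of the module $\mathsf D$.

**Lemma 6.4.** *Every generator is good in both variables. Only finitely many generators meet $\mathcal B^\circ\times\mathcal B$.*

*Proof.* Let $Q$ be a generator. Choose $\alpha:\Delta\to Q\langle d\rangle$ in $\mathsf D(Q)$ with nonzero image in $S_Q(Q)$. If $\alpha$ factors through a complex $K$ that is good in either variable, then $S_Q(K)\ne0$. So the first claim follows from Lemma 6.3.

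For the second, use $R$ in the second variable. Let $\Delta^\circ\to\Delta\to\Delta'$ be the triangle for $\mathcal B^\circ\times\mathcal B$ and its complement. Since $\mathcal B^\circ$ is a scheme of finite type, $\operatorname{Hom}(\Delta^\circ,Q\langle d\rangle)=0$ when $d$ exceeds a constant independent of $Q$. By Lemmas 6.3 and 2.3, the restriction of $\alpha$ to $\Delta^\circ$ therefore factors through a fixed good complex $K^\circ$ with finitely many summands.

By (2.2), the map $\Delta^\circ\to K^\circ$ extends to $\Delta$. After subtracting the resulting morphism from $\alpha$, we are left with one that comes from $\Delta'$. By Lemma 6.3, it factors through a good complex supported outside $\mathcal B^\circ\times\mathcal B$. So if $Q$ meets $\mathcal B^\circ\times\mathcal B$, it is a summand of $K^\circ$. ∎

### 6.3. Proof of Theorem 6.1

Fix a member $P$ of the cell that meets $\mathcal B^\circ$. Let $J$ generate the ideal of $\overline{\mathbb O}$.

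*Step 1: a generator attached to $P$.* We have $\operatorname{Hom}(\Delta,P\boxtimes\mathbb DP)=\operatorname{End}P=\mathbb C$, and this scalar can be computed on $\mathcal B^\circ\times\mathcal B^\circ$. Consider nonzero composites
$$\Delta\xrightarrow{\ \alpha\ }Q\langle d\rangle\xrightarrow{\ \beta\ }P\boxtimes\mathbb DP,$$
with $Q$ simple and $\alpha\in\mathsf D(Q)$. One exists, because $P$ is good. Choose one with $d$ minimal, which is possible because $\Delta$ is bounded above.

For $\alpha':\Delta\to K$ in $\mathsf D(K)$, consider the linear form $\beta'\mapsto\beta\beta'\alpha'$ on $\operatorname{Hom}(K,Q\langle d\rangle)$. By minimality, it kills the maps that vanish on perverse cohomology. It is therefore an element of $S_Q(K)$. This defines a nonzero map $\mathsf D\to S_Q$, so $Q$ is a generator.

Both orbits of $Q$ equal $\mathbb O$. Otherwise $\eta_J$ would be split at $Q$ in one of the variables, and $\beta\alpha$ would factor through $\Delta\to T_{J^*}\Delta$. This would split $\eta_J$ at $P$, contradicting Lemma 4.1.

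*Step 2: finiteness for $Q$.* Let $\Sigma$ be the set of summands $Q_1$ of the complexes $T_W^{(1)}Q$ that have first orbit $\mathbb O$ and meet $\mathcal B^\circ\times\mathcal B^\circ$. We show that $\Sigma$ is finite.

Let $Q_1\in\Sigma$. By Lemma 4.4, $S_{Q_1}$ is a quotient of some $\mathsf D\circ T_W^{(1)}$. By (6.1) and adjunction, there is a nonzero map $\mathsf D\to S_{Q_1}\circ T^{(2)}_{W^*}$. The degree filtration of the target then gives a generator $Q'$ such that $Q_1$ is a summand of $T_{W^*}^{(2)}Q'$. This $Q'$ meets $\mathcal B^\circ\times\mathcal B$, so it lies in a finite set by Lemma 6.4.

Now apply §§4–5 to the group $G\times G$, whose moduli stack is $\mathcal B\times\mathcal B$. By Lemmas 4.1 and 4.4, and because $Q'$ is good, the sheaves $Q,Q_1,Q'$ all have both orbits equal to $\mathbb O$. So they lie in one Hecke-lisse cell. Its centralizer is a product $Z_1\times Z_2$.

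The bimodule $M_{Q_1Q'}$ has a nonzero $Z_1$-invariant vector. Hence $\chi_{Q_1}=\chi_{Q'}$ on $U(\mathfrak z_1)^{Z_1}$. In the same way, $\chi_{Q_1}=\chi_Q$ on $U(\mathfrak z_2)^{Z_2}$. So $\chi_{Q_1}$ takes finitely many values, and $\Sigma$ is finite by Corollary 5.4.

*Step 3: transfer to $P$.* Let $P^\circ$ be the extension by zero of $P|_{\mathcal B^\circ}$. For a kernel $K$, put $K*P^\circ=p_{1!}(K\otimes p_2^*P^\circ)$. If $K$ is pure, this has weights $\le0$.

The maps $\alpha$ and $\beta$ give $P^\circ\to Q\langle d\rangle*P^\circ\to P$, and the composite is an isomorphism on $\mathcal B^\circ$. Precomposition with the first map, followed by restriction to $\mathcal B^\circ$, exhibits $S_P$ as a quotient of the module $\operatorname{Hom}(Q*P^\circ,-)$.

Let $P'$ be a member of the cell that meets $\mathcal B^\circ$. By Lemma 4.4, $S_{P'}$ is a quotient of $\operatorname{Hom}((T^{(1)}_WQ)*P^\circ,-)$ for some $W$. Split $T_W^{(1)}Q$ into three parts:

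* the summands that do not meet $\mathcal B^\circ\times\mathcal B^\circ$;
* the remaining summands whose first orbit is not $\mathbb O$;
* the summands in $\Sigma$.

For one of these parts $K$, the module $S_{P'}$ is a quotient of $\operatorname{Hom}(K*P^\circ,-)$. By Lemma 2.3, $P'$ is then a constituent of $K*P^\circ$.

For the first part, $K*P^\circ$ vanishes on $\mathcal B^\circ$, so this is impossible. For the second, $\eta_J$ is split at $K*P^\circ$. Every morphism from $K*P^\circ$ to a shift of $P'$ then factors through $\varepsilon_J$ at $P'$, which $S_{P'}$ kills. This is again impossible.

So $P'$ is a constituent of $Q_1*P^\circ$ for some $Q_1\in\Sigma$. These finitely many complexes have finitely many constituents meeting $\mathcal B^\circ$. ∎

## 7. The main theorem

Let $0\ne f\in\mathfrak H_\sigma$. After enlarging $D$, we may assume that the support of $f$ lies in a quasi-compact open subscheme $\mathcal B^\circ$. Put $\phi(P)=\langle\operatorname{tr}_1P,f\rangle$.

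By Proposition 3.2, there are Frobenius-stable Hecke-lisse simple sheaves with $\phi(P)\neq0$. Choose one with $\dim\mathbb O_P$ maximal, and let $\theta$ and $Z$ belong to its cell.

For $u\in\mathbb T$, the Hecke functors give an expansion $u\cdot\operatorname{tr}_1P=\sum c_{P'}(u)\operatorname{tr}_1P'$. Pairing with $f$, we obtain
$$u(\sigma)\,\phi(P)=\sum_{P'}c_{P'}(u)\,\phi(P').\tag{7.1}$$
By Lemma 4.1 and maximality, only Frobenius-stable members of the cell contribute. They meet $\mathcal B^\circ$. By Theorem 6.1, they therefore lie in a finite set independent of $u$. It remains to compute $c_{P'}(u)$.

### 7.1. The action of Frobenius

Fix such a $P'$, and put $M=M_{P'P}$. Choose $w\in\mathcal W$ of degree one. It acts diagonally on each $\mathsf m_{P'P}(W_1\otimes\dots\otimes W_m)$, and multiplies each $L_{W_i}$ by $q$.

Let $\varphi$ be $(-q^{1/2})^{-i}w$ in degree $i$. Then $\varphi$ commutes with $\mathrm{SL}_2^m$, and acts on each copy of $\Gamma$ by conjugation by $w$. So, in the proof of Proposition 4.5, it covers an automorphism of the orbit $\widehat G/Z$.

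It follows that $\theta$ extends to $\mathcal W\times\mathrm{SL}_2$. The possible images of $w$ form a coset $Zg$, and we write $\psi_a$ for the extension sending $w$ to $a$. It also follows that $\varphi$ acts on $(W\otimes M)^Z$ as $g\otimes g_M$, for an automorphism $g_M$ of $M$ compatible with conjugation by $g$ on $Z$.

Frobenius multiplies both $L$ and $\epsilon$ by $q$, so it commutes with heights. Hence $g_M$ is compatible with the left action of $U(\mathfrak z)$.

We normalize $g$ as follows. Let $H$ be the Zariski closure of the image of $\theta$. The identity component of its normalizer is $H^\circ Z^\circ$, and every component of an algebraic group contains an element of finite order. So we may arrange that a power of $g$ lies in $H$. Then $g$ acts on $Z$ with finite order, and normalizes a maximal compact subgroup $Z_c$.

For this $g$, the geometric monodromy group of $\psi_g|_{\mathcal W}$ has finite index in the arithmetic one. Its identity component is semisimple [De, 1.3.9]. So $\psi_g|_{\mathcal W}$ is pure of weight zero by [LL].

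For $a\in Z_cg$, a power of $\psi_a(\gamma)$ is the product of a power of $\psi_g(\gamma)$ and an element of $Z_c$ commuting with it. Thus every $\psi_a$ with $a\in Z_cg$ is an Arthur parameter. Write $u(a)=u(\sigma_{\psi_a})$.

### 7.2. Spectral expansion

Choose a point $a$ in each component of $Z_cg$. Let $T_a$ be a maximal torus of the centralizer of $a$ in $Z_c^\circ$.

**Lemma 7.1.** *There are Laurent polynomials $p_a$ on $T_a$ such that, for all $u\in\mathbb T$,*
$$c_{P'}(u)=\sum_a\int_{T_a}u(ta)\,p_a(t)\,dt.$$

*Proof.* By Corollary 5.4, $M$ is generated as a left module by a finite-dimensional subspace. We may take it stable under $Z$ and $g_M$. The associated graded module $\operatorname{gr}M$ is finitely generated over $\operatorname{Sym}\mathfrak z$. By Theorem 5.3, it is supported on the nilpotent cone.

Let $u$ be a product of Hecke operators at closed points. Let $\mathbf W$ be the tensor product of their representations over the corresponding geometric points. Then $c_{P'}(u)$ is the alternating trace of Frobenius on $\mathsf m_{P'P}(\mathbf W)$.

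By §7.1, this is the trace of $A\otimes g_M$ on $(\mathbf W\otimes M)^Z$. Here $A$ permutes the geometric points, and acts on each factor by $\sigma_{\psi_g}(\gamma)$ for some $\gamma$ of degree one. For $z\in Z$ we have $\operatorname{tr}(zA)=u(zg)$. Therefore
$$c_{P'}(u)=\lim_{s\to1^-}\int_{Z_c}u(zg)\sum_js^j\operatorname{tr}(zg_M\mid\operatorname{gr}_jM)\,dz.$$

Write $\mathfrak z=\mathfrak t_a\oplus\mathfrak z'$, where $\mathfrak t_a$ is the complexified Lie algebra of $T_a$ and $\mathfrak z'$ is stable under $T_a$ and $a$. Weyl's integration formula for a component of a compact group [We] reduces the integral over $Z_c^\circ a$ to one over $T_a$. The Jacobian is a constant times $\det(1-\operatorname{Ad}(ta)\mid\mathfrak z')$, which is nonzero almost everywhere.

The space $\mathfrak t_a$ contains no nonzero nilpotent element. Hence $\operatorname{gr}M$ is finitely generated over $\operatorname{Sym}\mathfrak z'$. By the Koszul complex, the series above, at $zg=ta$, equals
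$$\frac{p_a(t,s)}{\det(1-s\operatorname{Ad}(ta)\mid\mathfrak z')},$$
where $p_a(t,s)$ is a polynomial in $s$ and a Laurent polynomial in $t$.

For $|\zeta|=1$ and $0<s<1$ we have $|1-\zeta|\le2|1-s\zeta|$. So the ratio of the two determinants is bounded, and it tends to $1$ almost everywhere. The lemma follows by dominated convergence. ∎

### 7.3. Conclusion

*Proof of Theorem 1.1.* By (7.1) and Lemma 7.1, there are continuous functions $h_a$ such that
$$u(\sigma)=\sum_a\int_{T_a}u(ta)\,h_a(t)\,dt\qquad(u\in\mathbb T).\tag{7.2}$$

Regard $\mathbb T$ as an algebra of functions on the compact space $\{\sigma\}\sqcup\bigsqcup_aT_a$. It is closed under complex conjugation, which replaces a representation by its dual. At $\sigma$ this holds because $f$ is square-integrable. On $T_a$ it holds because each $\psi_{ta}$ is an Arthur parameter.

By the Stone–Weierstrass theorem, the two sides of (7.2) define the same measure on the set of characters of $\mathbb T$. So for some $a$, the set of $t\in T_a$ with $u(ta)=u(\sigma)$ for all $u$ has positive measure. By analyticity, it is all of $T_a$.

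Now $\sigma_{\psi_{ta}}(\mathrm{Frob}_x)=t^{\deg x}\sigma_{\psi_a}(\mathrm{Frob}_x)$, and the two factors commute. The eigenvalues of this element on the faithful representation $V$ can be independent of $t$ only if $T_a$ is trivial. The centralizer of $a$ in $Z$ is then finite, so $\psi_a$ is elliptic.

Since $\sigma$ and $\sigma_{\psi_a}$ define the same character of $\mathbb T$, Lemma 2.1 completes the proof. ∎

*Proof of Corollary 1.2.* Write $\sigma=\sigma_\psi$ with $\psi$ elliptic, and let $h$ be the neutral element of its $\mathfrak{sl}_2$-triple. The Satake parameter at $v$ is the semisimple part of $\psi(\mathrm{Frob}_v)q_v^{h/2}$. So each of (1) and (2) is equivalent to $h=0$.

Since $h$ centralizes $\sigma$ and $\psi$ is elliptic, $h=0$ exactly when $\sigma$ has finite centralizer. For semisimple $\sigma$, this is condition (3).

If $\pi$ were CAP, its Hecke eigenvalues would agree almost everywhere with those of a parameter in a proper Levi subgroup. The adjoint representation of such a parameter has nonzero invariants. By Chebotarev's theorem the same would hold for $\sigma$, contradicting (3). ∎
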